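\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Pic}{Pic}

\title{Flat bands of non-abelian alloys}
\author{Claude}
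\date{Autonomous unpublished manuscript}

\begin{document}


\begin{abstract}
We study Schr\"odinger and Dirac operators in the plane whose $\mathrm{U}(n)$ gauge field is periodic, or is obtained from a periodic one by placing independent random impurities in the cells. The single-site distribution is arbitrary. Each type of impurity defines a vector bundle over an elliptic curve, and we prove that the density of zero modes equals the largest mean degree of a subbundle common to these bundles. We deduce that the density of states is free of atoms for all bounded potentials if and only if the mean flux vanishes and the family of bundles is semistable. In the periodic case this determines the gauge fields for which the spectrum is always absolutely continuous. We also prove that, at zero mean flux, a generic impurity removes every flat band completely, however weak and dilute it is. This applies to twisted bilayer graphene at a magic angle.
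\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In 1973 Thomas \cite{Th} showed, by making the quasimomentum complex, that a periodic Schr\"odinger operator has no flat bands, so that its spectrum is absolutely continuous. Birman and Suslina \cite{BS} in the plane, and Sobolev \cite{So} in all dimensions, extended this to periodic magnetic potentials. For a random operator the counterpart of a flat band is an atom of the density of states. Excluding such atoms is Problem 14 of Simon's list \cite{Si}. Bourgain and Klein \cite{BK} solved it for bounded potentials in dimension at most three, without a magnetic field. For random magnetic fields, atoms have been excluded by Wegner estimates \cite{HK,EH}, which treat abelian fields and random variables with a density.

Both questions change when the vector potential takes values in matrices. Kuchment and Levendorskii \cite{KL} pointed out that, for operators with matrix coefficients, the method of Thomas leads to a holomorphic vector bundle over a torus, whose non-triviality blocks the argument. Flat bands do in fact occur. The chiral model of twisted bilayer graphene is a Dirac operator with a periodic $\mathrm{SU}(2)$ gauge field \cite{SGG}, and it has a flat band at the magic angles \cite{TKV,BEWZ,WL}. Huang and Stubbs \cite{HS} have found examples outside the chiral limit, and Becker, Oltman and Vogel \cite{BOV} have studied random perturbations of the chiral model. The zero modes of an abelian field are counted by its flux, by the theorem of Aharonov and Casher \cite{AC} and its periodic version \cite{DN} (see also \cite{BER}). In the examples just mentioned the flux is zero. This leaves the problem of deciding which non-abelian fields, periodic or random, admit flat bands, and how much of a flat band survives disorder.

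\

We solve this problem for planar gauge fields of alloy type with non-overlapping impurities. Let $X=\CC/\Lambda$ be an elliptic curve and let $(S,p)$ be a probability space. An \emph{alloy} is a family $(\nabla_s)_{s\in S}$ of unitary connections, on one hermitian bundle of rank $n$ and degree $d$ over $X$, which agree outside a convex set $K$ inside the period cell. Choosing $s$ independently in each cell gives a random gauge field on the plane, with a Cauchy--Riemann operator $D$. No regularity of $p$ is assumed, so periodic fields and Bernoulli disorder are included.

Each $\nabla_s$ defines a holomorphic bundle $E_s$ over $X$. A \emph{common subbundle} is a family of holomorphic subbundles $F_s\subset E_s$ which agree outside $K$. Our main result is the following formula for the number of zero modes per cell:
\begin{equation}\label{eq main}
\dim\ker D=\delta,\qquad \delta=\max_{F\text{ common}}\ \int_S\deg F_s\,dp(s).
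\end{equation}

The main step is a rigidity property. The zero modes of the infinite system are governed by a random subbundle over the plane. We show that changing one impurity does not move this subbundle anywhere outside that impurity. Independence then forces the subbundle to be deterministic between the impurities, and so it descends to $X$. This is a two-dimensional analogue of the non-random invariant subspaces of Furstenberg and Kifer \cite{FK}, and of Kotani's determinism theorem \cite{Kot}.

Next we add a bounded stationary matrix potential to the Schr\"odinger operator, or two such potentials on the diagonal of the Dirac operator. Every atom of the density of states then has mass at most $2\delta-d$. It follows that atoms are absent for all potentials exactly when $d=0$ and no common subbundle has positive mean degree. For a periodic field, the spectrum is absolutely continuous for all periodic potentials exactly when the associated bundle is semistable of degree zero.

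Formula \eqref{eq main} also shows that flat bands at zero flux are fragile. A periodic field and its perturbation by a generic impurity have no proper common subbundle. Hence at every concentration strictly between $0$ and $1$ there is almost surely no square integrable zero mode. A lattice model cannot behave in this way, since there an impurity has finite rank and removes only boundedly many states.

Our results are qualitative. They give no modulus of continuity for the density of states, and they do not address dimensions greater than two.

\

We now describe the contents of the sections.

Section \ref{sc review} recalls the holomorphic structure defined by a gauge field, the trace per unit area and the index formula.

Section \ref{sc zero} prepares the proof of \eqref{eq main}. We express the density of zero modes through subbundles over the plane [Proposition \ref{pr max}] and establish the rigidity property [Theorem \ref{tm rigidity}].

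In Section \ref{sc alloys} we define alloys and their semistability and prove \eqref{eq main}, allowing an additional constant magnetic field [Theorem \ref{tm alloy}].

Section \ref{sc flat} bounds the atoms of the density of states and derives the criteria for alloys [Theorem \ref{tm criterion}] and for periodic fields [Corollary \ref{co periodic}].

Section \ref{sc generic} treats generic impurities [Theorem \ref{tm generic}] and twisted bilayer graphene [Theorem \ref{tm graphene}]. The Appendix contains a lemma on holomorphic families of operators.

Throughout, $z=x+iy$, the lattice $\Lambda$ is scaled to have covolume $1$, and $Q$ is a fundamental parallelogram. The slope of a non-zero bundle is $\mu(F)=\deg F/\rk F$.

\section{Review on stationary gauge fields}\label{sc review}

\subsection{Gauge fields and holomorphic bundles}

A \emph{gauge field} of rank $n$ is a unitary connection on $\CC\times\CC^n$, given by two smooth hermitian matrix functions $A_1,A_2$. We write $\Pi_j=-i\partial_j-A_j$ and
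\[
B=-i[\Pi_1,\Pi_2],\qquad H=\Pi_1^2+\Pi_2^2,\qquad D=\Pi_1+i\Pi_2,\qquad
\Dd=\begin{pmatrix}0&D^*\\ D&0\end{pmatrix}.
\]
We always assume that the curvature is bounded, $\|B\|_\infty\le\beta$. The Dirac operator $\Dd$ and its square are essentially self-adjoint on $C_c^\infty$ by \cite{Ch}, and
\begin{equation}\label{eq weitz}
D^*D=H-B,\qquad DD^*=H+B.
\end{equation}
In particular $D$ and $D^*$ have the same domain.

Since $D=-2i\dbar-(A_1+iA_2)$, the gauge field is determined by $D$, and the term of order zero can be any smooth matrix function. The local solutions of $Du=0$ are the sections of a holomorphic vector bundle. Subbundles are always holomorphic. A set of holomorphic sections \emph{generates} the unique subbundle that agrees with their span outside a discrete set.

Let $F$ be a subbundle, or a quotient of two subbundles, with the induced metric. Its \emph{flux density} $c(F)$ is the smooth function such that
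\begin{equation}\label{eq PL}
\tfrac1{2\pi}\Delta\log|w|=[w=0]-c(F)
\end{equation}
for every non-zero local holomorphic section $w$ of $\det F$. Here $[w=0]$ is the counting measure of the zeros. We have $c(G/F)=c(G)-c(F)$. If $P$ is the orthogonal projection onto a subbundle $F$, the Gauss--Codazzi equation \cite[Chapter I]{Ko} gives
\begin{equation}\label{eq CW}
2\pi\,c(F)\le\tr(PB),
\end{equation}
with equality for the whole bundle.

Applied to the line generated by a holomorphic section $u$, these formulas show that
\begin{equation}\label{eq sub}
|u|^2e^{\beta|z-z_0|^2/2}\ \text{ is subharmonic for every } z_0.
\end{equation}
Hence $|u(z_0)|^2\le C_\beta\int_{|z-z_0|<1}|u|^2$. A square integrable holomorphic section is therefore bounded, and its restriction to a coset of a lattice is in $\ell^2$, with a uniform bound.

We use two operations on gauge fields.
\begin{itemize}
\item The \emph{dual} has potentials $-A_j^{T}$. If $u$ is holomorphic and $\xi$ is holomorphic for the dual, then $\xi^Tu$ is a holomorphic function. Complex conjugation identifies $\ker D^*$ with the square integrable holomorphic sections of the dual.
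\item For $t\in\RR$, the \emph{twist by $t$} adds $\pi t(-y,x)$ to $(A_1,A_2)$, and so adds $2\pi t$ to $B$. Its holomorphic sections are the products $e^{-\pi t|z|^2/2}u$ with $Du=0$. It has the same subbundles, and $c(F)$ increases by $t\rk F$.
\end{itemize}

\subsection{The density of states}

Let $\Lambda$ act ergodically on a standard probability space $\Omega$, preserving the measure. Consider a projective representation of $\Lambda$ of the form $(U_\gamma f)(z)=g_\gamma(z)f(z-\gamma)$, with $g_\gamma:\CC\to\mathrm U(n)$ smooth. A measurable family of operators, subspaces or subbundles indexed by $\omega\in\Omega$ is \emph{stationary} if $U_\gamma$ carries the member at $\omega$ to the member at $\gamma\omega$.

A \emph{stationary gauge field} $\Ee$ is a measurable family of gauge fields with stationary $\Pi_1,\Pi_2$ and a common bound $\beta$. The dual $\Ee^*$ and the twists $\Ee(t)$ are stationary too. For the twist one multiplies $g_\gamma$ by $e^{i\pi t\operatorname{Im}(\bar\gamma z)}$. A stationary subbundle $\Ff$ has almost surely constant rank, and its \emph{degree} is
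\[
\deg\Ff=\EE\int_Qc(\Ff_\omega).
\]
By \eqref{eq CW} this lies in $[-\infty,\beta\rk\Ff/2\pi]$.

The uniformly bounded stationary operators form a von Neumann algebra, with the faithful normal semifinite trace
\[
\tau(T)=\EE\,\tr(1_QT_\omega1_Q);
\]
see \cite{Co,LPV}. The \emph{dimension} of a stationary closed subspace is the trace of its orthogonal projection. It has the following standard properties.
\begin{itemize}
\item $\dim\Vv=0$ if and only if $\Vv_\omega=0$ almost surely.
\item It is continuous along decreasing sequences of subspaces of finite dimension.
\item For a bounded stationary operator $T$ defined on $\Vv$,
\begin{equation}\label{eq rank}
\dim\Vv=\dim\ker T+\dim\overline{\im T}.
\end{equation}
\end{itemize}
These properties do not require ergodicity. They also hold for direct sums and for spaces of $\ell^2$ sections over lattice cosets. When $\Lambda$ is replaced by a sublattice we keep the normalization per unit area, so that dimensions do not change.

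A \emph{potential} is a bounded stationary hermitian matrix function. It may depend on further randomness, that is, it may be defined on any measure preserving extension of $\Omega$. The \emph{density of states} of a stationary self-adjoint operator $T$ is the measure $I\mapsto\tau(1_I(T))$. Its mass at $\lambda$ is $\dim\ker(T-\lambda)$.

For a stationary subbundle $\Ff\subset\Ee$, let $Z(\Ff)$ be the space of its square integrable holomorphic sections, and put $h(\Ff)=\dim Z(\Ff)$. Thus $h(\Ee)=\dim\ker D$ and $h(\Ee^*)=\dim\ker D^*$. The next formula is a form of the index theorem of Connes \cite{Co}. We recall the argument.

\begin{proposition}\label{pr index}
The spectral projections of $\Dd$ on bounded intervals have finite trace, and
\[
h(\Ee)-h(\Ee^*)=\deg\Ee.
\]
\end{proposition}

\begin{proof}
By the diamagnetic inequality \cite{HSU}, the matrix $4\pi s\,e^{-sH}(z,z)$ has norm at most $1$. It tends to the identity as $s\to0$, because the coefficients are smooth. The Dyson expansion and H\"older's inequality give
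\[
\tau\big(e^{-s(H\mp B)}\big)=\tau(e^{-sH})\pm s\,\tau(Be^{-sH})+O(s)\qquad(s\to0),
\]
and these traces are finite. By \eqref{eq weitz} and the polar decomposition of $D$, their difference is $h(\Ee)-h(\Ee^*)$ for every $s$. By dominated convergence it tends to $\frac1{2\pi}\EE\int_Q\tr B=\deg\Ee$.
\end{proof}

\section{Zero modes of stationary gauge fields}\label{sc zero}

\subsection{Zero modes in terms of subbundles}

Let $\Ee^+$ be the stationary subbundle generated by $Z(\Ee)$. We first bound the number of zero modes by counting zeros with Jensen's formula.

\begin{lemma}\label{lm jensen}
Let $\Ff\subset\Ee^+$ be a stationary subbundle of finite degree. Then
\[
h(\Ee)-h(\Ff)\le\deg\Ee^+-\deg\Ff.
\]
\end{lemma}

\begin{proof}
Put $\Gg=\Ee^+/\Ff$ and $q=\rk\Gg$. If $q=0$ both sides vanish, so let $q>0$. Fix an integer $N\ge1$ and a convergent sequence $z_1,z_2,\dots$ of points that are distinct modulo $N\Lambda$. Define $\Vv_0=Z(\Ee)$ and
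\[
\Vv_j=\{u\in\Vv_{j-1}:\ u(z)\in\Ff(z)\text{ for all }z\in z_j+N\Lambda\}.
\]
These spaces are stationary for $N\Lambda$. By the identity theorem their intersection is $Z(\Ff)$. Let $r_j(\omega)$ be the maximum, over $z\in\CC$, of the dimension of the image of $\Vv_j$ in the fibre $\Gg(z)$. Then $q=r_0\ge r_1\ge\cdots$.

Evaluation modulo $\Ff$ on $z_j+N\Lambda$ is a bounded operator on $\Vv_{j-1}$ with kernel $\Vv_j$. At each point its values lie in a space of dimension at most $r_{j-1}$. By \eqref{eq rank}, $\dim\Vv_{j-1}-\dim\Vv_j\le N^{-2}\,\EE\,r_{j-1}$. Summing over $j$,
\begin{equation}\label{eq count}
h(\Ee)-h(\Ff)\le\frac q{N^2}+\frac1{N^2}\,\EE\sum_{j\ge1}r_j.
\end{equation}

Fix $\omega$ and $k\ge1$. Starting from $\Vv_k$ and successively extending bases over the field of meromorphic functions, choose $u_1,\dots,u_q\in\Vv_0$, generically independent modulo $\Ff$, such that $u_1,\dots,u_{r_j}\in\Vv_j$ for all $j\le k$. Their wedge product is a bounded non-zero holomorphic section $w$ of $\det\Gg$. It vanishes to order at least $r_j$ on $z_j+N\Lambda$ for $1\le j\le k$.

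Take $z_0$ with $w(z_0)\ne0$, and let $m(\rho)$ count the zeros of $w$ in $|z-z_0|<\rho$. By \eqref{eq PL} and Jensen's formula,
\[
\int_0^R\Big(m(\rho)-\int_{|z-z_0|<\rho}c(\Gg)\Big)\frac{d\rho}\rho
\]
is bounded above as $R\to\infty$. The functions $c(\Ee^+)$ and $c(\Ff)$ are bounded above, and $\deg\Ff$ is finite. So the ergodic theorem shows that, almost surely, the average of $c(\Gg)$ over these discs tends to $\deg\Ee^+-\deg\Ff$. It follows that
\[
\frac1{N^2}\sum_{j=1}^kr_j\le\liminf_{\rho\to\infty}\frac{m(\rho)}{\pi\rho^2}\le\deg\Ee^+-\deg\Ff .
\]
Let $k\to\infty$, substitute in \eqref{eq count}, and let $N\to\infty$.
\end{proof}

\begin{lemma}\label{lm lower}
Every stationary subbundle satisfies $h(\Ff)\ge\deg\Ff$.
\end{lemma}

\begin{proof}
We may assume that $\deg\Ff$ is finite. For a positive integer $m$, Proposition \ref{pr index} and Lemma \ref{lm jensen} for the zero subbundle give
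\[
\deg\Ee+nm\le h(\Ee(m))\le\deg\Ee(m)^+\le\Big(m+\frac\beta{2\pi}\Big)\rk\Ee(m)^+.
\]
So $\Ee(m)^+=\Ee(m)$ for large $m$. For such an $m$, Lemma \ref{lm jensen} applies to $\Ff(m)$ and yields
\[
h(\Ff(m))\ge h(\Ee(m))-\deg\Ee(m)+\deg\Ff(m)\ge\deg\Ff+m\rk\Ff.
\]

The twist by $m$ of the trivial field of rank one descends to a line bundle of degree $m$ over $X$. Let $\theta$ be the lift of a holomorphic section with $m$ simple zeros. By \eqref{eq rank}, the elements of $Z(\Ff(m))$ that vanish at all zeros of $\theta$ form a stationary space of dimension at least $\deg\Ff$.

For $u$ in this space, $v=u/\theta$ is a holomorphic section of $\Ff$. The periodic function $|\theta|$ is bounded below outside small discs centred at its zeros. By \eqref{eq sub}, the integral of $|v|^2$ over one of these discs is at most a constant times its integral over a surrounding annulus. Thus $u\mapsto v$ is a bounded injection into $Z(\Ff)$. It is stationary once the $U_\gamma$ are multiplied by suitable constants, and \eqref{eq rank} gives the result.
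\end{proof}

\begin{proposition}\label{pr max}
We have $h(\Ee)=\deg\Ee^+=\max_{\Ff}\deg\Ff$, where $\Ff$ runs over the stationary subbundles.
\end{proposition}

\begin{proof}
The two lemmas give $\deg\Ff\le h(\Ff)\le h(\Ee)\le\deg\Ee^+$ for every $\Ff$, and $\Ee^+$ is one of these subbundles.
\end{proof}

\subsection{Rigidity under local changes}

Zero modes depend on the field everywhere in the plane. Nevertheless, a subbundle that realizes the maximum in Proposition \ref{pr max} can be chosen so that a local change of the field has only a local effect.

\begin{theorem}\label{tm rigidity}
Let $t_0\in\RR$. There are a stationary subbundle $\Ff\subset\Ee$ and a set $\Omega_0$ of full measure with the following properties.
\begin{enumerate}[(i)]
\item $h(\Ee(t_0))=\deg\Ff+t_0\rk\Ff$.
\item If $\omega,\omega'\in\Omega_0$ and the gauge fields at $\omega$ and $\omega'$ coincide outside a compact set $C$ with connected complement, then $\Ff_\omega=\Ff_{\omega'}$ outside $C$.
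\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{pr max},
\[
\phi(t):=h(\Ee(t))=\max_{\Gg\subset\Ee}\,(\deg\Gg+t\rk\Gg),
\]
and the maximum is attained at $\Ee(t)^+$, regarded as a subbundle of $\Ee$. So $\phi$ is the maximum of at most $n+1$ affine functions, and $\phi'(t)=\rk\Ee(t)^+$ wherever $\phi$ is differentiable. The same applies to $\phi_*(t)=h(\Ee^*(t))$. Proposition \ref{pr index} gives
\begin{equation}\label{eq dual}
\phi(t)-\phi_*(-t)=\deg\Ee+nt.
\end{equation}

Choose an interval $(t_0-\eps,t_0)$ on which $\phi$ is affine, and two points $t<t'$ in it. Put
\[
\Ff=\Ee(t)^+\subset\Ee,\qquad \Ff'=\Ee^*(-t')^+\subset\Ee^*.
\]
The affine function $s\mapsto\deg\Ff+s\rk\Ff$ lies below $\phi$ and meets it at $t$. It therefore equals $\phi$ on the closure of the interval, which proves (i). Differentiating \eqref{eq dual} at $t'$ gives $\rk\Ff+\rk\Ff'=n$. Let $\Omega_0$ be the set on which both ranks take their almost sure values.

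Let $\omega,\omega'$ be as in (ii). Square integrable holomorphic sections of a twist are bounded. So $\Ff_{\omega'}$ and $\Ff'_\omega$ are generated by holomorphic sections $u$ and $\xi$ with
\[
|u|=O\big(e^{\pi t|z|^2/2}\big),\qquad|\xi|=O\big(e^{-\pi t'|z|^2/2}\big).
\]
The two fields agree outside $C$, so $\xi^Tu$ is holomorphic there. Since $t<t'$, it decays faster than every power of $z$. Its Laurent series at infinity is zero, and hence it vanishes on $\CC\setminus C$. By the equality of ranks, $\Ff_{\omega'}$ is the annihilator of $\Ff'_\omega$ outside $C$. Taking $\omega'=\omega$ shows that $\Ff_\omega$ is the same annihilator.
\end{proof}

\section{Description of the zero modes of an alloy}\label{sc alloys}

\subsection{Alloys and common subbundles}

Let $K$ be a compact convex set with non-empty interior, contained in the interior of $Q$. We identify it with its image in $X$. Fix a smooth hermitian bundle of rank $n$ and degree $d$ over $X$, and a standard probability space $(S,p)$.

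An \emph{alloy} is a measurable family $(\nabla_s)_{s\in S}$ of smooth unitary connections on this bundle, which agree outside $K$ and have uniformly bounded curvatures $B_s$. The holomorphic bundles $E_s$ that they define are the \emph{pure phases}.

Pull the bundle back to $\CC$ and trivialize it unitarily. The deck transformations then act by operators $U_\gamma$ as in Section \ref{sc review}. Give $\Omega=S^\Lambda$ the product measure and the shift action. For $\omega\in\Omega$, take the connection that equals the lift of $\nabla_{\omega_\gamma}$ on $Q+\gamma$. This defines the stationary gauge field $\Ee$ of the alloy. The twist $\Ee(t)$ describes the alloy in an additional constant magnetic field, with $t$ flux quanta per cell.

A \emph{common subbundle} $F$ is a measurable family of subbundles $F_s\subset E_s$, defined for almost every $s$, whose restriction to $X\setminus K$ does not depend on $s$. We put
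\[
\deg F=\int_S\deg F_s\,dp(s),\qquad \delta(t)=\sup_F\,(\deg F+t\rk F).
\]
The zero subbundle and the whole bundle are included in the supremum. The alloy is \emph{semistable} if $\mu(F)\le d/n$ for every non-zero common subbundle. When $S$ is a point this is the usual notion for a vector bundle.

\subsection{The density of zero modes}

\begin{theorem}\label{tm alloy}
For every alloy and every $t\in\RR$, the supremum defining $\delta(t)$ is attained, and the operator $D$ of $\Ee(t)$ satisfies
\[
\dim\ker D=\delta(t),\qquad\dim\ker D^*=\delta(t)-d-nt.
\]
\end{theorem}

\begin{proof}
Given a common subbundle $F$, place $F_{\omega_\gamma}$ on the cell $Q+\gamma$. The pieces agree near the boundaries of the cells, and form a stationary subbundle of degree $\deg F$. Hence $h(\Ee(t))\ge\delta(t)$ by Proposition \ref{pr max}.

For the converse we use an elementary fact. Let $Y$ be a random variable on $S^\Lambda$ with values in a standard Borel space, and let $J\subset\Lambda$. Suppose that, for each $\gamma\in J$, replacing $\omega_\gamma$ by an independent copy almost surely leaves $Y$ unchanged. Then $Y$ is almost surely a function of the coordinates outside $J$. Indeed, we may take $Y$ real and bounded. It is then fixed by integration over any finite set of coordinates in $J$, and these integrals converge in $L^2$ to the integral over all of them.

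Take $\Ff$ from Theorem \ref{tm rigidity} with $t_0=t$. Let $\omega'$ be obtained from $\omega$ by resampling $\omega_\gamma$. Almost surely both lie in $\Omega_0$, and their fields agree outside $K+\gamma$. So $\Ff_\omega=\Ff_{\omega'}$ outside $K+\gamma$.

Apply the fact above with $J=\Lambda$ to the restriction of $\Ff_\omega$ to $\CC\setminus(K+\Lambda)$. This restriction is deterministic. By stationarity it is invariant under the $U_\gamma$, so it descends to a subbundle $F^\circ$ over $X\setminus K$. Now apply the fact with $J=\Lambda\setminus\{0\}$ to the restriction of $\Ff_\omega$ to the interior of $Q$. This restriction is a measurable function of $s=\omega_0$. For almost every $s$ it is holomorphic for $\nabla_s$ and agrees with $F^\circ$ outside $K$. It therefore extends $F^\circ$ to a subbundle $F_s\subset E_s$.

We have obtained a common subbundle $F$ with $\int_Qc(\Ff_\omega)=\deg F_{\omega_0}$ almost surely. Thus $\deg F=\deg\Ff$, and $h(\Ee(t))=\deg F+t\rk F\le\delta(t)$. The second formula follows from Proposition \ref{pr index}.
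\end{proof}

\begin{corollary}
Let $S$ be finite, with probabilities $p_s>0$, and let $t=0$. The density of zero modes is a convex function of the $p_s$, and each of its values is an integer linear combination of the $p_s$.
\end{corollary}

\begin{remark}\label{rm example}
A flat band can survive in part. Take $E_0=L\oplus L^{-1}$ with $\deg L=k\ge1$, and holomorphic frames $e_1$ of $L$ and $e_2$ of $L^{-1}$ near an interior point $z_1$ of $K$. Let $\chi$ be a smooth function equal to $0$ near $z_1$ and to $1$ outside a small disc. Define $E_1$ by replacing $\dbar$, in these frames, with $\dbar+(z-z_1)^{-1}(\dbar\chi)M$, where $Me_1=e_2$ and $Me_2=0$.

The section $(z-z_1)e_1+(1-\chi)e_2$ extends $L$ to a subbundle of $E_1$ of degree $k-1$. Any other common line subbundle maps non-trivially to the quotients, so it has degree at most $0$ in both phases. If the impurity has probability $p$, Theorem \ref{tm alloy} gives $\dim\ker D=k-p$.
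\end{remark}

\section{Flat bands}\label{sc flat}

\subsection{Eigenspaces in terms of zero modes}

In this subsection $\Ee$ is any stationary gauge field. We follow the method of Thomas \cite{Th}, with the dimension of Section \ref{sc review} in place of the Floquet decomposition. Fix potentials $W_1,W_2$. For $a,b\in\CC$ put
\[
T(a,b)=\begin{pmatrix}W_1&D^*+b\\ D+a&W_2\end{pmatrix},\qquad\nu(a,b)=\dim\ker T(a,b).
\]
Conjugation by a plane wave $e^{i(k_1x+k_2y)}$ preserves stationarity and the trace. It replaces $D$ with $D+k$, where $k=k_1+ik_2$. Hence
\begin{equation}\label{eq gauge}
\nu(a+k,b+\bar k)=\nu(a,b).
\end{equation}

\begin{lemma}\label{lm complex}
For every $\kappa>0$ we have $\nu(0,2i\kappa)\ge\nu(0,0)$.
\end{lemma}

\begin{proof}
Write $T(\zeta,\zeta)(\Dd+i)^{-1}=1+C(\zeta)$. Here $C(\zeta)$ is a bounded affine function of $\zeta$ multiplied on the right by $(\Dd+i)^{-1}$. Fix $R>\kappa$. Let $q$ be the spectral projection of $\Dd$ on an interval so large that $\|C(\zeta)(1-q)\|\le\frac12$ for $|\zeta|\le R+1$. Then $\tau(q)<\infty$, and
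\[
1+C=\big(1+C(1-q)\big)(1+Gq),\qquad G=\big(1+C(1-q)\big)^{-1}C.
\]
The projection $q$ maps $\ker(1+Gq)$ isomorphically onto the kernel of $J(\zeta)=q+qG(\zeta)q$ in $\im q$, with inverse $-G$. So $J$ is a holomorphic family in a finite von Neumann algebra, and $\dim\ker J(\zeta)=\nu(\zeta,\zeta)$.

By \eqref{eq gauge} this dimension is $\nu(0,0)$ for real $\zeta$, and is $\nu(0,2i\kappa)$ for $\zeta=i\kappa$. Apply Lemma \ref{lm appendix} and let $R\to\infty$.
\end{proof}

\begin{lemma}\label{lm large}
We have $\limsup_{|b|\to\infty}\nu(0,b)\le h(\Ee)+h(\Ee^*)$.
\end{lemma}

\begin{proof}
For a closed operator $Y$, write $e_r(Y)=1_{[0,r]}(|Y|)$. Put $D_1=D$ and $D_2=D^*+b$. The kernel of $T(0,b)$ consists of the solutions of
\begin{equation}\label{eq system}
D_1u_1=-W_2u_2,\qquad D_2u_2=-W_1u_1.
\end{equation}
Let $\eta>0$, and let $w$ bound both $\|W_j\|$. The operator $D_2$ is conjugate to $D^*$ by a plane wave. So there is $\eps>0$, independent of $b$, with
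\[
\tau(e_\eps(D_1))+\tau(e_\eps(D_2))\le h(\Ee)+h(\Ee^*)+\eta.
\]
Choose $R$ with $w/R\le1/8$ and $w^2/R\le\eps/8$.

For $f$ in the domain of $D$ we have $\bar bf=D_2^*f-Df$. Hence
\[
|b|\,\|e_R(D_2)f\|\le R\|f\|+\|Df\|.
\]
Thus $e_R(D_2)\to0$ strongly as $|b|\to\infty$, and likewise $e_R(D_2^*)\to0$. Define
\[
Y_1=e_R(D_2^*)\,W_1\,e_R(D_1),\qquad Y_2=e_R(D_1^*)\,W_2\,e_R(D_2).
\]
The projections $e_R(D_1)$ and $e_R(D_1^*)$ have finite trace and do not depend on $b$. By dominated convergence, $\tau(Y_1^*Y_1)$ and $\tau(Y_2Y_2^*)$ tend to $0$. For large $|b|$, the traces of the two projections $1-e_{\eps/8}(Y_j)$ therefore add up to at most $\eta$.

Suppose that $\nu(0,b)>h(\Ee)+h(\Ee^*)+2\eta$ for such a $b$. By \eqref{eq rank}, with positive probability \eqref{eq system} has a solution of norm $1$ with
\[
e_\eps(D_j)u_j=0,\qquad\|Y_ju_j\|\le\eps/8\qquad(j=1,2).
\]
Write $u_j=u_j'+u_j''$, where $u_j'=e_R(D_j)u_j$. Since $\|D_ju_j\|\le w$, we have $\|u_j''\|\le w/R$. The identity $D_1e_R(D_1)=e_R(D_1^*)D_1$ on the domain of $D_1$ gives
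\[
\eps\|u_1'\|\le\|D_1u_1'\|=\|e_R(D_1^*)W_2u_2\|\le\|Y_2u_2\|+w\|u_2''\|\le\eps/4.
\]
So $\|u_1\|\le3/8$. The same argument gives $\|u_2\|\le3/8$, which contradicts the normalization.
\end{proof}

\begin{proposition}\label{pr atoms}
Let $V,V_1,V_2$ be potentials. Every atom of the density of states of $H+V$, or of $\Dd+\diag(V_1,V_2)$, has mass at most $h(\Ee)+h(\Ee^*)$.
\end{proposition}

\begin{proof}
The two lemmas give $\nu(0,0)\le h(\Ee)+h(\Ee^*)$. For the Dirac operator at energy $\lambda$, take $W_j=V_j-\lambda$. For $H+V$, take $W_1=V+B-\lambda$ and $W_2=-1$. By \eqref{eq weitz}, the map $u\mapsto(u,Du)$ is then a bounded stationary injection of $\ker(H+V-\lambda)$ into $\ker T(0,0)$.
\end{proof}

\subsection{The criterion for alloys and for periodic fields}

\begin{theorem}\label{tm criterion}
Consider an alloy of rank $n$ and degree $d$, and the operators $H$ and $\Dd$ of $\Ee(t)$. For all potentials, the atoms of the densities of states of $H+V$ and $\Dd+\diag(V_1,V_2)$ have mass at most $2\delta(t)-d-nt$. Moreover, the following are equivalent.
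\begin{enumerate}[(i)]
\item The mean flux $d+nt$ is zero and the alloy is semistable.
\item Almost surely $\ker\Dd=0$.
\item The density of states of $H+V$ has no atoms, for every potential $V$.
\item The density of states of $\Dd+\diag(V_1,V_2)$ has no atoms, for all potentials $V_1,V_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
The bound follows from Theorem \ref{tm alloy} and Proposition \ref{pr atoms}. By Theorem \ref{tm alloy}, (ii) says that $\delta(t)=0=d+nt$, and this is a restatement of (i). The bound shows that it implies (iii) and (iv). Conversely, (ii) follows from (iii) by taking $V=\pm B$ in \eqref{eq weitz}, and from (iv) by taking $V_1=V_2=0$.
\end{proof}

\begin{corollary}\label{co small}
Let $d=t=0$. The conditions of Theorem \ref{tm criterion} hold if almost every pure phase is semistable. In particular they hold if
\[
\int_X\tr|B_s|<4\pi\quad\text{for almost every } s.
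\]
For $n\ge2$ the constant $4\pi$ cannot be increased.
\end{corollary}

\begin{proof}
The first statement is immediate from the definition of $\deg F$. Since $\int_X\tr B_s=0$, inequality \eqref{eq CW} gives $\deg F_s\le\frac1{4\pi}\int_X\tr|B_s|$ for every subbundle of $E_s$. An integer less than $1$ is at most $0$, so the curvature bound implies semistability. Finally, let $L$ have degree $1$ and constant curvature. The direct sum of $L$, $L^{-1}$ and a trivial bundle is unstable, and its integral equals $4\pi$.
\end{proof}

\begin{corollary}\label{co periodic}
Let $\nabla$ be a smooth unitary connection over $X$, with associated holomorphic bundle $E$, and lift it to the plane. The operator $H+V$ has purely absolutely continuous spectrum for every bounded periodic hermitian $V$ if and only if $E$ is semistable of degree zero. The same holds for the operators $\Dd+\diag(V_1,V_2)$.
\end{corollary}

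\begin{proof}
Apply Theorem \ref{tm criterion} with $S$ a point and $t=0$, noting that the potentials used there to prove (ii) are periodic. In this case the atoms of the density of states are exactly the eigenvalues. There is no singular continuous spectrum, because the Floquet fibres form an analytic family with compact resolvent \cite{GN}.
\end{proof}

\begin{remark}
By Atiyah's classification \cite{At}, the bundles in Corollary \ref{co periodic} are the iterated extensions of line bundles of degree zero. So the bundle met in \cite{KL} need not be trivial, or even split, for the planar operators considered here.
\end{remark}

\section{Generic impurities}\label{sc generic}

\subsection{The general case}

Fix a unitary connection $\nabla_0$ of rank $n\ge2$ over $X$, with operator $D_0$ and holomorphic bundle $E_0$. Let $\Ii$ be the Fr\'echet space of smooth traceless endomorphisms supported in $K$. For $a\in\Ii$, let $\nabla_a$ be the unitary connection with operator $D_0+a$, and let $E_a$ be its holomorphic bundle. We call $a$ \emph{irreducible} if no subbundles of $E_0$ and $E_a$ of rank $0<r<n$ agree outside $K$.

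\begin{theorem}\label{tm generic}
The irreducible impurities form a dense $G_\delta$ subset of $\Ii$.
\end{theorem}

\begin{proof}
We begin with density. After a small dilation we may assume that $a$ is supported in a compact convex set $K'$ in the interior of $K$. Choose an open disc $O\subset K\setminus K'$, a holomorphic frame of $E_0$ over $O$, and disjoint closed discs $O_1,O_2\subset O$ with centres $z_1,z_2$. Let $\psi_j$ be a smooth function equal to $1/(z-z_j)$ outside $O_j$.

Choose numbers $m_1,\dots,m_n$ with sum zero such that the sums $m_I=\sum_{i\in I}m_i$, over subsets $I$ of any given size, are distinct. Let $M_1,M_2$ be constant matrices with these eigenvalues and no common proper non-zero invariant subspace. In the chosen frame $D_0=-2i\dbar$. For $\eps\ne0$ define
\begin{equation}\label{eq bump}
a'=a+b,\qquad b=-2i\eps\big((\dbar\psi_1)M_1+(\dbar\psi_2)M_2\big).
\end{equation}
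We claim that $a'$ is irreducible.

Suppose that $F\subset E_0$ and $F'\subset E_{a'}$ have rank $0<r<n$ and agree outside $K$. By the identity theorem they agree on the connected set $X\setminus(K'\cup O_1\cup O_2)$. Near $O_j$, the holomorphic sections of $E_{a'}$ are $e^{-\eps\psi_jM_j}f$ with $\dbar f=0$. In an eigenbasis of $M_j$, the Pl\"ucker coordinates of $F$ and $F'$ therefore have the form $f_I$ and $g_Ie^{-\eps m_I\psi_j}$, where $f_I$ and $g_I$ are holomorphic on a disc slightly larger than $O_j$.

If $f_I$ and $f_J$ are both non-zero for some $I\ne J$, then on an annulus around $O_j$
\[
\exp\frac{\eps(m_I-m_J)}{z-z_j}=\frac{g_If_J}{g_Jf_I}.
\]
The identity extends to the punctured disc. This is impossible, because the left side has an essential singularity at $z_j$ and the right side is meromorphic. So $F$ is a constant $M_j$-invariant subspace near $O_j$, and hence on all of $O$. This holds for both $j$, contrary to the choice of $M_1$ and $M_2$. The claim follows, and letting $\eps\to0$ proves density.

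For $0<r<n$ and $k\ge0$, let $\Ii_{r,k}$ be the set of $a$ for which $E_0$ and $E_a$ have subbundles of rank $r$ and degree at least $-k$ that agree outside $K$. It remains to show that $\Ii_{r,k}$ is closed.

Let $a_i\to a$ with $a_i\in\Ii_{r,k}$, and let $F_i\subset E_0$ and $F_i'\subset E_{a_i}$ be such subbundles. By \eqref{eq CW} their degrees are bounded, so we may assume them constant. The subbundle $F_i'$ is given by a decomposable holomorphic section $w_i'$ of $\bigwedge^rE_{a_i}\otimes(\det F_i')^{-1}$. The components of $\Pic(X)$ are compact. After passing to a subsequence, we may therefore realize the $\det F_i'$ by convergent holomorphic structures on one smooth hermitian line bundle.

Normalize $w_i'$ in $L^2$. By elliptic estimates a subsequence converges smoothly to a non-zero decomposable holomorphic section $w'$. It generates a subbundle of $E_a$ of rank $r$ and degree at least $-k$, since zeros of $w'$ only raise the degree. Treat the $F_i$ in the same way. The two limit sections are pointwise proportional outside $K$, so the subbundles they generate agree there. Thus $a\in\Ii_{r,k}$.
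\end{proof}

\begin{corollary}\label{co generic}
Let $a$ be irreducible, and consider any alloy in which both $\nabla_0$ and $\nabla_a$ have positive probability. Then
\[
\delta(t)=\max(0,d+nt).
\]
If $d+nt=0$, all the conditions of Theorem \ref{tm criterion} hold.
\end{corollary}

\begin{proof}
The only common subbundles are zero and the whole bundle.
\end{proof}

\begin{remark}
Let $E_0$ be unstable of degree zero. In the pure phase, the density of zero modes is the maximum of its Harder--Narasimhan polygon \cite{HN}, which is a positive integer. With an irreducible impurity it is $0$ at every concentration in $(0,1)$. So the density of zero modes is discontinuous at concentration zero, unlike in Remark \ref{rm example}.
\end{remark}

\subsection{The case of twisted bilayer graphene}

The chiral model of \cite{TKV} is the Dirac operator associated with
\[
D_0=-2i\dbar+\begin{pmatrix}0&U_1\\ U_2&0\end{pmatrix}
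\]
on the trivial bundle of rank two. Here $U_1(z)=\alpha U(z)$ and $U_2(z)=\alpha U(-z)$, the function $U$ is a non-zero trigonometric polynomial, and $\alpha\ne0$ is inversely proportional to the twisting angle. We take $\Lambda$ to be a lattice of periods of $U$. The full Bistritzer--MacDonald Hamiltonian is obtained by adding a potential of the form $\diag(V_1,V_2)$.

A defect in the tunnelling between the layers changes $U_1$ and $U_2$ only. Such defects form the closed subspace $\Ii_0\subset\Ii$ of off-diagonal matrices.

\begin{theorem}\label{tm graphene}
Let $U_1,U_2$ be smooth and periodic, and suppose that the zero set of $U_1$ has empty interior. For all $a$ in a dense $G_\delta$ subset of $\Ii_0$, and all $0<p<1$, the following holds. If the defect $a$ is placed in each cell independently with probability $p$, then $\ker\Dd=0$ almost surely, and the density of states of $\Dd+\diag(V_1,V_2)$ has no atoms for any potentials $V_1,V_2$.
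\end{theorem}

\begin{proof}
By Theorem \ref{tm generic} and Corollary \ref{co generic}, it is enough to show that irreducible impurities are dense in $\Ii_0$. Start from $a\in\Ii_0$ supported in $K'$, and carry out the construction \eqref{eq bump} in a disc $O$ on which $|U_1|$ is bounded below. Write $b=(b_{ij})$ in the standard frame. For small $\eps$, put
\[
g=\begin{pmatrix}1&0\\ \sigma&1\end{pmatrix},\qquad\sigma=-\frac{b_{11}}{U_1+b_{12}},
\]
with $\sigma=0$ outside $O$.

Write $g^{-1}(D_0+a+b)g=D_0+a''$. The matrix $a''$ is traceless and equals $a$ outside $O$. On $O$ its upper left entry is $b_{11}+(U_1+b_{12})\sigma=0$. Hence $a''\in\Ii_0$. The map $g$ is a holomorphic isomorphism $E_{a''}\to E_{a+b}$ which is the identity outside $K$, so $a''$ is irreducible. Finally, $a''\to a$ as $\eps\to0$.
\end{proof}

\appendix

\section{A lemma on holomorphic families of operators}

The lemma below replaces the analytic continuation of Floquet eigenvalues. The subharmonic function in its proof is the one introduced by Brown \cite{Br}. Subharmonicity was first applied to the density of states by Craig and Simon \cite{CS}.

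\begin{lemma}\label{lm appendix}
Let $J$ be a holomorphic function near the disc $|\zeta|\le R$, with values in a von Neumann algebra with a finite faithful normal trace $\tau$. Suppose that $\dim\ker J(\zeta)\ge\nu$ for all $\zeta\in[-R,R]$. Then, for $0<\kappa<R$,
\[
\dim\ker J(i\kappa)\ge\Big(1-\frac4\pi\arctan\frac\kappa R\Big)\nu.
\]
\end{lemma}

\begin{proof}
Scale $J$ so that $\|J\|\le\frac12$ on the disc. For $0<\eps<\frac12$ put $f_\eps=\tau\log(J^*J+\eps)$. Differentiation gives
\[
\partial_\zeta\partial_{\bar\zeta}f_\eps=\eps\,\tau\big((J^*J+\eps)^{-1}(J')^*(JJ^*+\eps)^{-1}J'\big)\ge0,
\]
so $f_\eps$ is subharmonic. It is at most $0$ on the disc, and at most $\nu\log\eps$ on the real diameter. In the upper half-disc, the harmonic measure of the diameter seen from $i\kappa$ is $\vartheta=1-\frac4\pi\arctan\frac\kappa R$. Hence $f_\eps(i\kappa)\le\vartheta\nu\log\eps$.

Let $m$ be the spectral distribution of $J(i\kappa)^*J(i\kappa)$ with respect to $\tau$. Dividing by $\log\eps$, we get
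\[
\int\frac{\log(s+\eps)}{\log\eps}\,dm(s)\ge\vartheta\nu.
\]
The integrand lies between $0$ and $1$, and tends to the indicator function of $\{0\}$ as $\eps\to0$. So the left side tends to $\dim\ker J(i\kappa)$.
\end{proof}

\end{document}
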